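\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{EX}{Example}[section]

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RUC}{\mathrm{RUC}}

\title{Pre-adjunctions and the amenability of gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

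\begin{document}
\maketitle

\begin{abstract}
  In 2004 Carey and Grundling asked whether the groups of continuous and of smooth maps
  from a compact manifold to $U(n)$ or $SU(n)$ are amenable in their natural topologies.

  We adapt Ma\v sulovi\'c's pre-adjunctions, which transfer the Ramsey property between categories,
  so that they transfer amenability between topological groups. With this tool we show that
  $C(X,K)$ is amenable for every compact Hausdorff space $X$ and every compact Lie group $K$.
  The same holds for continuous gauge groups of nontrivial bundles, and for unitary groups of
  subhomogeneous $C^*$-algebras in the norm topology.

  For smooth maps the answer is negative. Using a nonlinear heat flow we show that $C^\infty(M,K)$
  is not amenable if $K$ is connected and nonabelian and the dimension of $M$ is large enough.

  \bigskip

  \noindent \textbf{AMS Subj.\ Classification (2020):} 43A07, 22E67, 05D10, 46L05
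\end{abstract}

\section{Introduction}

Amenability was introduced by von Neumann in 1929 for discrete groups and was later extended to all
topological groups. A topological group is \emph{amenable} if each of its continuous actions on a nonempty compact
Hausdorff space preserves a regular probability measure. Equivalently, each of its continuous actions on a unital
$C^*$-algebra has an invariant state.

Motivated by the search for gauge invariant states in quantum field theory, Carey and Grundling~\cite{CG}
asked whether the \emph{gauge groups} $C(M,K)$ and $C^\infty(M,K)$ are amenable in their natural topologies,
where $M$ is a compact manifold and $K$ is $U(n)$ or $SU(n)$. They proved amenability for a coarser topology.
For the uniform topology, the work of M.-P.~Malliavin and P.~Malliavin~\cite{MM} on Wiener measures gives a
positive answer when $M$ is an interval or a circle. Pestov~\cite{Pestov} proved a related property,
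skew-amenability, for paths and loops of finite energy (see also~\cite{PS}). Alekseev, Schmidt and Thom~\cite{AST}
used the one-dimensional theory to verify cases of their conjecture on the amenability of unitary groups of $C^*$-algebras.
As far as we know, the question has not been decided for $K = SU(2)$ and any manifold of dimension at least two,
either for continuous or for smooth maps.

Our starting point is the observation of Moore~\cite{Moore}, extended to metric structures by Ka\"ichouh~\cite{Kai},
that amenability is a convex form of the Ramsey property. We recall this in Section~\ref{sec.prelim}.
Ma\v sulovi\'c~\cite{Mas} showed that the Ramsey property passes from one category to another along a
\emph{pre-adjunction}. This is an encoding of morphisms which need not respect composition, provided that every
morphism of the target can be imitated by some morphism of the source. In Section~\ref{sec.PA} we formulate an
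approximate version of this notion for topological groups and show that it transfers amenability.

In Section~\ref{sec.cont} we answer the question for continuous maps. We encode a map on a square
by finitely many paths, and in general a map on a cube by finitely many maps on a cube of smaller dimension.
The encoding is far from being a homomorphism, but it is a pre-adjunction. It follows that
\emph{the continuous gauge group of every principal bundle with a compact Lie structure group
over a compact Hausdorff space is amenable} (Theorems~\ref{thm.cont} and~\ref{thm.bundle}).
As a consequence, the unitary group of every unital subhomogeneous $C^*$-algebra is amenable in the norm topology,
as the conjecture of~\cite{AST} predicts (Corollary~\ref{cor.cstar}).

In Section~\ref{sec.smooth} we show that the answer for smooth maps is the opposite one:
\emph{if $K$ is a nonabelian compact connected Lie group and $\dim M \ge d_0(K)$, then $C^\infty(M,K)$ is not amenable}
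(Theorem~\ref{thm.smooth}). Here too the proof rests on a map which respects translations only
approximately, but this time the map is produced by a parabolic equation.

The argument of Section~\ref{sec.smooth} needs the dimension to be large. It does not decide the smooth case
in small dimensions, and in particular not in dimensions $2$, $3$ and~$4$.

\section{Preliminaries}
\label{sec.prelim}

This section introduces the groups we work with and collects the standard facts on amenability that we use.
Proofs of these facts can be found in~\cite{GH}.

\subsection{Groups of maps}

Throughout, $I = [0,1]$, compact spaces are Hausdorff, and $K$ is a compact Lie group with identity component $K^0$ and
Lie algebra $\kk$. We realize $K$ as a group of unitary matrices, so that the operator norm gives a bi-invariant metric on it.

Let $H$ be a group with a bounded bi-invariant metric $\dist$ and let $X$ be a compact space. The group
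$C(X,H)$ of continuous maps, with pointwise multiplication, carries the supremum metric, which is again bounded and
bi-invariant. For a closed set $Z \subseteq X$ let $C(X,Z;H)$ be the subgroup of maps equal to $1$ on $Z$.

\begin{EX}
  $(a)$ The \emph{path group} of $H$ is $PH = C(I,\{0\};H)$.

  $(b)$ By a \emph{$K$-bundle} we mean a locally trivial bundle of groups $\calK$ over $X$ with fiber $K$ whose
  transition functions take values in the inner automorphisms of $K$. Its fibers inherit the metric of $K$.
  We write $\Gamma(X,Z;\calK)$ for the group of continuous sections equal to $1$ on $Z$, with the supremum metric.
  If $\calK$ is the adjoint bundle of a principal bundle, then $\Gamma(X,\varnothing;\calK)$ is the continuous gauge
  group of that principal bundle.

  $(c)$ For a compact smooth manifold $M$, possibly with boundary, the group $C^\infty(M,K)$ carries the topology of
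  uniform convergence of all derivatives. The coarser $C^k$ topology takes into account derivatives of order at most $k$.
\end{EX}

\subsection{Amenable groups}

Let $G$ be a topological group. By $\RUC(G)$ we denote the space of bounded functions $\phi : G \to \RR$ such that
$\sup_{x \in G} |\phi(gx) - \phi(x)| \to 0$ as $g \to 1$. For $g \in G$ put $\phi^g(x) = \phi(gx)$.
If $\phi \in \RUC(G)$, then $\phi^g \in \RUC(G)$ and the map $g \mapsto \phi^g$ is norm continuous.
A \emph{mean} is a positive linear functional $\mu$ on $\RUC(G)$ with $\mu(1) = 1$. The group $G$ is amenable
if and only if it has an \emph{invariant} mean, that is, one with $\mu(\phi^g) = \mu(\phi)$ for all $\phi$ and $g$.

We use the following facts.
\begin{itemize}
\item[(A1)] Discrete groups which are locally finite or locally nilpotent are amenable.
\item[(A2)] Amenability passes to open subgroups and to extensions. Hence, if $\pi : G \to Q$ is a continuous open homomorphism
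  and both $\ker \pi$ and $Q$ are amenable, then so is $G$. In particular, finite products of amenable groups are amenable.
\end{itemize}

A map $\Phi : H \to G$ between topological groups is \emph{right uniformly continuous} if for every identity
neighborhood $V \subseteq G$ there is an identity neighborhood $W \subseteq H$ with $\Phi(Wu) \subseteq V\Phi(u)$ for all $u \in H$.
In that case $\phi \circ \Phi \in \RUC(H)$ for every $\phi \in \RUC(G)$. Lipschitz maps between groups with bi-invariant
metrics are right uniformly continuous.

\subsection{Amenability as a Ramsey property}

Think of the elements of $\RUC(G)$ as colorings of $G$. The Ramsey property would ask for a translate $Fx$ of a given
finite set $F$ on which a coloring is almost constant. Amenability asks for this only on average over $x$.
Indeed, the set of means is weak$^*$ compact, so $G$ is amenable if and only if
\begin{itemize}
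\item[(CR)] there is a net of means $\mu_i$ such that $\mu_i(\phi^g) - \mu_i(\phi) \to 0$ for all $\phi \in \RUC(G)$
  and all $g$ in a dense subset of $G$.
\end{itemize}
This is the form in which we use the convex Ramsey property of~\cite{Moore, Kai}.

\section{Amenability and pre-adjunctions}
\label{sec.PA}

A pre-adjunction in the sense of~\cite{Mas} is given by maps $\Phi$ between hom-sets such that for all suitable morphisms $u$ and $f$
there is a morphism $v$ with $\Phi(u) \cdot f = \Phi(u \cdot v)$. We regard groups as categories with one object, write
composition in the opposite order, and make two changes. Equality is required only up to a prescribed error and for
finitely many $f$ at a time. On the other hand, $v$ may not depend on $u$, because we are going to average over $u$.

\begin{DEF}
  Let $\CC$ be a class of topological groups and let $G$ be a topological group. A \emph{pre-adjunction between $\CC$ and $G$}
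  assigns to every finite set $F \subseteq G$ and every identity neighborhood $V \subseteq G$ a group $H \in \CC$
  and a right uniformly continuous map $\Phi : H \to G$ such that
  \begin{itemize}
  \item[(PA)] for every $f \in F$ there is a $v \in H$ with $f \cdot \Phi(u) \in V \cdot \Phi(v \cdot u)$ for all $u \in H$.
  \end{itemize}
\end{DEF}

\begin{THM}\label{thm.PA}
  If there is a pre-adjunction between a class of amenable groups and $G$, then $G$ is amenable.
\end{THM}
\begin{proof}
  Given $F$ and $V$, take the corresponding $H$ and $\Phi$ and an invariant mean $\mu$ of $H$. Then
  $\mu_{F,V}(\phi) = \mu(\phi \circ \Phi)$ is a mean of $G$. Let $f \in F$ and let $v$ be as in (PA).
  Since $\mu$ is invariant,
  $$
    |\mu_{F,V}(\phi^f) - \mu_{F,V}(\phi)| = \big|\mu\big(\phi^f \circ \Phi - (\phi \circ \Phi)^v\big)\big|
    \le \sup_{g \in V} \|\phi^g - \phi\|_\infty .
  $$
  Thus the net $(\mu_{F,V})$, with $F$ increasing and $V$ decreasing, satisfies (CR).
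\end{proof}

\begin{EX}\label{ex.PA}
  $(a)$ Suppose that every finite subset of $G$ lies in the closure of the image of a continuous homomorphism $\Phi : H \to G$
  with $H$ amenable. Then $G$ is amenable: in (PA) choose $v$ with $f \in V\Phi(v)$.

  $(b)$ If $C(X,K)$ is amenable and $x_0 \in X$, then $C(X,\{x_0\};K)$ is amenable. Take the Lipschitz map
  $\Phi(u) = u \cdot u(x_0)^{-1}$. If $f(x_0) = 1$ then $f\Phi(u) = \Phi(fu)$, so (PA) holds with $v = f$.
\end{EX}

We need one amenable group to start from, and it is provided by the known one-dimensional case. For completeness
we include a proof, which is a discrete version of the argument with Wiener measures.

\begin{THM}[cf.\ \cite{MM, Pestov}]\label{thm.MM}
  The path group $PK$ is amenable.
\end{THM}
\begin{proof}
  We may assume that $K$ is connected. Let $U$ be a closed conjugation invariant neighborhood of $1$ on which
  $\log$ is defined and Lipschitz. Let $q \ge 0$ be a smooth class function supported in $U$ with $\int_K q^2 = 1$.
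  For $y \in U^N$ define $\Lambda(y) \in PK$ by
  $$
    \Lambda(y)\big(\tfrac{j - 1 + s}{N}\big) = \exp(s \log y_j)\, y_{j-1} \cdots y_1 \qquad (1 \le j \le N,\ s \in I).
  $$
  Let $\mu_N(\phi)$ be the expectation of $\phi(\Lambda(y))$ when $y$ has density $\prod_j q(y_j)^2$ with respect to
  the Haar measure of $K^N$.

  Fix a Lipschitz path $f \in PK$. Put $f_j = f(j/N)$ and $h_j = f_j f_{j-1}^{-1}$, so that $\dist(h_j, 1) = O(1/N)$, and let
  $$
    y'_j = f_j y_j f_{j-1}^{-1} = h_j \cdot (f_{j-1} y_j f_{j-1}^{-1}).
  $$
  Then $y'_{j-1} \cdots y'_1 = f_{j-1} y_{j-1} \cdots y_1$. Since $\log$ is Lipschitz and commutes with conjugation,
  $\dist(\Lambda(y'), f\Lambda(y)) = O(1/N)$ whenever $y, y' \in U^N$.

  The density of $y'$ is $\prod_j q(h_j^{-1} y'_j)^2$. The inner product in $L^2(K^N)$ of the square roots of the two densities is
  $$
    \prod_{j=1}^N \Big(1 - \tfrac12 \|q - q(h_j^{-1}\,\cdot\,)\|_2^2\Big) = 1 - O(1/N).
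  $$
  Hence the laws of $y$ and $y'$ are at total variation distance $O(N^{-1/2})$. In particular, $y' \in U^N$ with probability
  tending to $1$. Therefore $\mu_N(\phi^f) - \mu_N(\phi) \to 0$ for all $\phi \in \RUC(PK)$.
  Lipschitz paths are dense in $PK$, so (CR) holds.
\end{proof}

In this proof each of the $N$ edges of a subdivided interval costs $O(N^{-2})$. A subdivided $m$-dimensional cube has about $N^m$ edges,
so the same count gives nothing for $m \ge 2$. The next section avoids such estimates altogether.

\section{Continuous gauge groups and unitary groups}
\label{sec.cont}

The map $\Lambda$ above is defined only on a part of $K^N$, because there is no continuous rule for joining all the points of $K$ to the identity.
In $PK$ there is such a rule, and this is enough to obtain a pre-adjunction.

Let $H$ be a group with a bounded bi-invariant metric. A \emph{contraction} of $H$ is a $1$-Lipschitz map
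$c : H \to PH$ such that $c(h)(1) = h$ for all $h \in H$.

\begin{LEM}\label{lem.step}
  If $H$ is amenable and has a contraction, then $C(I,H)$ is amenable.
\end{LEM}
\begin{proof}
  By (A2) and Theorem~\ref{thm.PA} it is enough to construct a pre-adjunction between the class of finite powers of $H$ and $C(I,H)$.
  Let $F \subseteq C(I,H)$ be finite and let $V$ contain the closed ball of radius $\delta > 0$ around the identity.
  Choose $N$ so that $\dist(f(t), f(t')) \le \delta/2$ whenever $f \in F$ and $|t - t'| \le 1/N$.
  For $u = (u_0, \ldots, u_N) \in H^{N+1}$ put
  $$
    \Phi(u)\big(\tfrac{j + s}{N}\big) = u_j \cdot c(u_j^{-1} u_{j+1})(s) \qquad (0 \le j < N,\ s \in I).
  $$
  The right-hand side equals $u_j$ for $s = 0$ and $u_{j+1}$ for $s = 1$, so $\Phi(u) \in C(I,H)$.
  The map $\Phi$ is $3$-Lipschitz for the maximum metric on $H^{N+1}$.

  \medskip

  \textit{Example.} The group $H = PK$ has the contraction $c(h)(s)(r) = h(sr)$. In this case $\Phi$ turns $N + 1$ paths into
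  the map on the square given by
  $$
    \big(\tfrac{j + s}{N},\, r\big) \mapsto u_j(r)\, u_j(sr)^{-1}\, u_{j+1}(sr).
  $$
  Consecutive paths need not be close. If both are multiplied on the left by the same path $g$, then the factors
  $g(sr)^{-1}$ and $g(sr)$ cancel, and the whole strip is multiplied by $g(r)$.

  \medskip

  To verify (PA), take $f \in F$ and let $v_j = f(j/N)$ for $0 \le j \le N$. At $t = (j + s)/N$ we have
  \begin{align*}
    (f \cdot \Phi(u))(t) &= f(t)\, u_j \cdot c(u_j^{-1} u_{j+1})(s),\\
    \Phi(v \cdot u)(t)   &= v_j\, u_j \cdot c(u_j^{-1} v_j^{-1} v_{j+1} u_{j+1})(s).
  \end{align*}
  The metric is bi-invariant and $c$ is $1$-Lipschitz, so the distance between these two elements is at most
  $\dist(f(t), v_j) + \dist(v_j, v_{j+1}) \le \delta$, for every $u$.
\end{proof}

\begin{THM}\label{thm.cont}
  The group $C(X,K)$ is amenable for every compact space $X$ and every compact Lie group $K$.
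\end{THM}
\begin{proof}
  Let $H_m = C(I^m, PK)$. The formula
  $$
    c(h)(s)(t)(r) = h(t)(sr) \qquad (t \in I^m,\ r, s \in I)
  $$
  defines a contraction of $H_m$. (Continuity in $s$ follows from the uniform continuity of $h$ on $I^m \times I$.)
  Since $H_0 = PK$ and $H_{m+1} = C(I, H_m)$, Theorem~\ref{thm.MM} and Lemma~\ref{lem.step} show by induction that every $H_m$ is amenable.

  Let $G = C(X,K)$ and let $G_0$ be the subgroup generated by the maps $\exp \xi$ with $\xi \in C(X,\kk)$. It is normal, open and
  path connected, so it is the path component of the identity.

  \medskip

  Claim. $G_0$ is amenable.

  Proof. A finite subset of $G_0$ lies in the group generated by some $\exp \xi_1, \ldots, \exp \xi_\ell$.
  The map $p = (\xi_1, \ldots, \xi_\ell)$ sends $X$ into a cube $Q \subseteq \kk^\ell$. Consider the continuous homomorphism
  $$
    \Phi : C(Q, PK) \to G, \qquad \Phi(h)(x) = h(p(x))(1).
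  $$
  Its domain is isomorphic to some $H_m$, hence amenable and path connected. So its image lies in $G_0$.
  The image contains $\exp \xi_i$, as we see by taking $h(z_1, \ldots, z_\ell)(r) = \exp(r z_i)$.
  The claim now follows from Example~\ref{ex.PA}~$(a)$.

  \medskip

  By (A2) it remains to show that the discrete group $G/G_0$ is amenable. Let $G_1 = C(X,K^0)$.
  The quotient $G/G_1$ embeds into a power of the finite group $K/K^0$, so it is locally finite.
  The quotient $G_1/G_0$ is the group $[X,K^0]$ of homotopy classes of maps. Any $\ell$ maps $X \to K^0$ factor through
  $Y = (K^0)^\ell$, so their classes lie in a homomorphic image of $[Y,K^0]$. By a theorem of Whitehead~\cite{Wh},
  the group $[Y,K^0]$ is nilpotent for every finite complex $Y$. Thus $G_1/G_0$ is locally nilpotent, and (A1) and (A2) complete the proof.
\end{proof}

\begin{THM}\label{thm.bundle}
  The group $\Gamma(X,Z;\calK)$ is amenable for every $K$-bundle $\calK$ over a compact space $X$ and every closed $Z \subseteq X$.
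\end{THM}
\begin{proof}
  Assume first that the bundle is trivial. For $Z = \varnothing$ this is Theorem~\ref{thm.cont}. Otherwise $C(X,Z;K)$ is the group
  of maps on the compact space $X/Z$ which are equal to $1$ at the collapsed point, and Example~\ref{ex.PA}~$(b)$ applies.

  In general, cover $X$ by closed sets $Y_1, \ldots, Y_\ell$ over which $\calK$ is trivial. Put
  $X_j = Z \cup Y_1 \cup \ldots \cup Y_j$ and $G_j = \Gamma(X, X_j; \calK)$ for $0 \le j \le \ell$. Restriction to $Y_j$ is a
  continuous homomorphism
  $$
    G_{j-1} \to C(Y_j,\, Y_j \cap X_{j-1};\, K)
  $$
  with kernel $G_j$. It is also open. Indeed, an element of the target close to $1$ has the form $\exp \xi$, where $\xi$ is small and vanishes
  on $Y_j \cap X_{j-1}$. Extend $\xi$ by zero to $X_j$, and then, by the Tietze theorem, to a section of the bundle of Lie algebras over $X$
  with the same supremum norm. The exponential of this section is a preimage close to $1$.

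  The group $G_\ell$ is trivial, so by (A2) the groups $G_{\ell - 1}, \ldots, G_0$ are amenable.
\end{proof}

Recall that a $C^*$-algebra is \emph{subhomogeneous} if the dimensions of its irreducible representations have a finite upper bound.

\begin{COR}\label{cor.cstar}
  Let $A$ be a unital subhomogeneous $C^*$-algebra, or an inductive limit of such algebras with unital connecting maps.
  Then the unitary group of $A$ is amenable in the norm topology.
\end{COR}
\begin{proof}
  For a $C^*$-algebra $B$ let $U(B)$ be the group of unitaries in $1 + B$, where $1$ is an adjoined unit. For unital $B$ this is
  isomorphic to the usual unitary group. If $B'$ is a closed ideal of $B$, the homomorphism $U(B) \to U(B/B')$ has kernel $U(B')$.
  It is open, because self-adjoint elements lift with the same norm.

  A subhomogeneous algebra has a finite chain of closed ideals in which every quotient $B$ is the algebra of sections, vanishing at infinity,
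  of a locally trivial bundle of matrix algebras over a locally compact Hausdorff space $Y$~\cite{Dix, Fell}.
  The elements of $U(B)$ equal to $1$ outside a given relatively compact open set $O \subseteq Y$ form a group
  $\Gamma(\overline O, \partial O; \calK)$ with a unitary group as the fiber. These subgroups are directed, and their union is dense: apply to a unitary a
  continuous self-map of the circle which is close to the identity and equal to $1$ near $1$.
  So $U(B)$ is amenable by Theorem~\ref{thm.bundle} and Example~\ref{ex.PA}~$(a)$, and the subhomogeneous case follows from (A2).

  In an inductive limit the unitaries coming from the terms of the system are dense, so Example~\ref{ex.PA}~$(a)$ applies once more.
\end{proof}

\section{Smooth gauge groups}
\label{sec.smooth}

The error in Lemma~\ref{lem.step} is uniformly small, but nothing controls its derivatives. We now show that in high dimension
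no other encoding can repair this. We shall find $g^\alpha \in C^\infty(M,K)$ and functions
$\phi_\alpha \in \RUC(C^\infty(M,K))$, indexed by a finite set, such that
\begin{equation}\label{eq.ponzi}
  \inf_x \sum_\alpha \big(\phi_\alpha(g^\alpha x) - \phi_\alpha(x)\big) > 0.
\end{equation}
This is a Ponzi scheme in the spirit of~\cite{BW}. It rules out an invariant mean, which would vanish on the sum.

The construction goes as follows. Multiplying $x$ by $g$ rotates and shifts the connection $dx\, x^{-1}$. This gives~\eqref{eq.ponzi}
with unbounded functions. To make them bounded we run a heat flow with a cubic damping term. The damping also erases the shift, so we
add a quadratic term which restores a part of it when $K$ is nonabelian. This term is one of those that occur in the Yang--Mills heat flow
(see~\cite{Don}). The estimates use Bernstein's classical method of applying the maximum principle to auxiliary functions.

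From now on $K$ is connected and nonabelian. Fix a simple ideal $\sss$ of $\kk$, let $n = \dim \sss$, and let $\pr : \kk \to \sss$ be the
projection along the complementary ideal. Give $\sss$ the $\Ad$-invariant inner product $\langle \xi, \xi' \rangle = -\mathrm{tr}(\ad \xi \ad \xi')$ and
an orthonormal basis $\eta_1, \ldots, \eta_n$. Then $\ad \xi$ is skew-symmetric and
\begin{equation}\label{eq.killing}
  \sum_{k} |[\xi, \eta_k]|^2 = |\xi|^2, \qquad |[\xi, \xi']| \le |\xi|\,|\xi'|.
\end{equation}

Let $\TT^d = (\RR/2\pi\ZZ)^d$, with the Haar probability measure. A \emph{field} is a smooth map $b = (b_1, \ldots, b_d) : \TT^d \to \sss^d$.
Operators on $\sss$ act on fields componentwise. All norms $|\cdot|$ are pointwise and Euclidean, with squares summed over all indices.
Thus $|\nabla b|^2 = \sum_{i,j} |\partial_i b_j|^2$, and for a finite family of fields $u = (u^\alpha)$ we have $|u|^2 = \sum_\alpha |u^\alpha|^2$.
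For fields $b$ and $b'$ define a field $J(b,b')$ and an operator $P_b$ on $\sss$ by
$$
  J(b,b')_i = \sum_j [b_j, \partial_i b'_j], \qquad P_b = -\sum_j (\ad b_j)^2 .
$$
By~\eqref{eq.killing}, $|J(b,b')| \le |b|\,|\nabla b'|$, and $P_b$ is positive semidefinite with trace $|b|^2$.
For $g \in C^\infty(\TT^d,K)$ define fields $\omega(g)$ and $\Omega(g)$ by
$\omega(g)_i = \pr(g^{-1} \partial_i g)$ and $\Omega(g)_i = \pr((\partial_i g)\, g^{-1})$. Then
\begin{equation}\label{eq.cocycle}
  \Omega(gx) = \Ad_g\big(\omega(g) + \Omega(x)\big).
\end{equation}

We denote time by $\tau$ and put $D = \partial_\tau - \Delta$, so that $D|b|^2 = 2\langle b, Db \rangle - 2|\nabla b|^2$.
We use the maximum principle in the following form. If a smooth function $Z$ on $[0,T] \times \TT^d$ is less than $\sigma$ at
time $0$ and later reaches $\sigma$, then $DZ \ge 0$ at a point where this first happens. Our flow is
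\begin{equation}\label{eq.flow}
  Db = \eps J(b,b) - |b|^2 b .
\end{equation}

\begin{LEM}\label{lem.flow}
  Let $0 < \eps \le 1/6$. For every initial field, \eqref{eq.flow} has a unique smooth solution on $[0,\infty) \times \TT^d$. Put
  $$
    \Psi = \tau^2 |\nabla b|^2 + 4\tau |b|^2, \qquad W = \tau |\nabla b|^2 + \tau^2 |\nabla^2 b|^2 .
  $$
  Then $\tau |b|^2 \le 1$, $\Psi \le 6$ and $D\Psi \le 4|b|^2 - W$.
\end{LEM}
\begin{proof}
  This is a semilinear parabolic system, so a unique smooth solution exists for a short time and continues as long as $b$ and $\nabla b$
  stay bounded~\cite[Chapter~15]{Taylor}. It therefore suffices to prove the estimates while the solution exists. First,
  $$
    D|b|^2 \le 2\eps |b|^2 |\nabla b| - 2|b|^4 - 2|\nabla b|^2 \le -|b|^4 - |\nabla b|^2 .
  $$
  Hence $D(\tau |b|^2) \le |b|^2 (1 - \tau |b|^2)$, and $\tau |b|^2$ cannot reach any level $\sigma > 1$.

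  Next, $|\nabla J(b,b)| \le |\nabla b|^2 + |b|\,|\nabla^2 b|$ and $\langle \nabla b, \nabla(|b|^2 b) \rangle \ge |b|^2 |\nabla b|^2$. So
  \begin{align*}
    D|\nabla b|^2 &\le 2\eps |\nabla b|^3 + 2\eps |b|\,|\nabla b|\,|\nabla^2 b| - 2|b|^2 |\nabla b|^2 - 2|\nabla^2 b|^2\\
                  &\le 2\eps |\nabla b|^3 - |\nabla^2 b|^2 .
  \end{align*}
  Combining the two inequalities,
  $$
    D\Psi \le (2\eps\tau |\nabla b| - 2)\,\tau |\nabla b|^2 - \tau^2 |\nabla^2 b|^2 + 4|b|^2 (1 - \tau |b|^2).
  $$
  Wherever $\Psi \le 6$ we have $2\eps\tau|\nabla b| \le 1$, and therefore
  $$
    D\Psi \le -W + 4|b|^2(1 - \tau|b|^2).
  $$
  At a point where $\Psi = 6$ we have $\tau W \ge \tau^2 |\nabla b|^2 \ge 2$, which gives $\tau D\Psi \le -2 + 1 < 0$.
  Since $\Psi = 0$ at time $0$, it never reaches $6$, and the bound on $D\Psi$ holds everywhere.
\end{proof}

These bounds depend neither on $d$ nor on the initial field. The next lemma says that the flow retains a definite part of the shift
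in~\eqref{eq.cocycle}, again uniformly in the initial field. Put
$$
  \theta = \sqrt{1 - 1/n}, \qquad \theta' = (1 + \theta)/2 < 1 .
$$

\begin{LEM}\label{lem.compare}
  There are $\eps \in (0, 1/6]$ and $d \ge 1$, depending only on $n$, such that for every $R \ge 1$ there is a $\tau_0 \in (0,1]$ with the following property.
  Let $(g^\alpha)$ be a finite family in $C^\infty(\TT^d,K)$, let $\omega^\alpha = \omega(g^\alpha)$, and assume that for some $0 < \lambda \le 1$ we have, at every point,
  \begin{equation}\label{eq.hyp}
    \sum_\alpha \langle \omega^\alpha, y \rangle^2 \le \lambda^2 |y|^2 \quad (y \in \sss^d), \qquad |\nabla \omega| + |\nabla^2 \omega| \le R\lambda .
  \end{equation}
  Let $x \in C^\infty(\TT^d,K)$, let $b$ and $b^\alpha$ be the solutions of~\eqref{eq.flow} with initial fields $\eps\Omega(x)$ and $\eps\Omega(g^\alpha x)$,
  and define $e^\alpha$ by
  $$
    \Ad_{g^\alpha}^{-1}\, b^\alpha = b + \eps(\omega^\alpha + e^\alpha).
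  $$
  Then $|e| \le \theta' \lambda \sqrt{nd}$ on $[0,\tau_0] \times \TT^d$.
\end{LEM}
\begin{proof}
  We shall choose $\eps \le 1/6$ at the end. Given $\eps$, let $d$ be the least integer such that $\delta = (nd)^{-1/2} \le \eps^2/3$.
  The letter $C$ denotes absolute constants, and $L$ denotes constants depending only on $n$, $\eps$, $d$ and $R$. Both may change from line to line.
  We always assume that $\tau \le 1$.

  Put $E = \lambda\sqrt{nd}$ and $u = e/E$. By~\eqref{eq.cocycle}, $u = 0$ at time $0$. We have to show that $|u| \le \theta'$ up to time $\tau_0$.
  In the identities below the index $\alpha$ is suppressed, while norms refer to whole families.

  Let $T$ be a linear operator on $\sss^d$. Applying the first inequality in~\eqref{eq.hyp} to the rows of $T$ we get
  \begin{equation}\label{eq.HS}
    E^{-1} |T\omega| \le \delta\, \|T\|_{\mathrm{HS}},
  \end{equation}
  where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm. In particular, $|\omega| \le E$. For a field $q$ let
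  $$
    a(q) = E^{-1}\Big(\frac2\eps \sum_j [\omega_j, \partial_j q] + \eps J(\omega, q)\Big).
  $$
  By~\eqref{eq.killing}, the operators $y \mapsto \sum_j [y_j, \partial_j q]$ and $y \mapsto J(y,q)$ both have Hilbert--Schmidt norm $|\nabla q|$.
  So~\eqref{eq.HS} and the choice of $d$ give
  \begin{equation}\label{eq.a}
    |a(q)| \le \delta(2/\eps + \eps)\,|\nabla q| \le \eps |\nabla q| .
  \end{equation}
  Let $p = \eps J(u,b) + a(b)$.

  \medskip

  Claim 1. We have
  \begin{equation}\label{eq.u}
    Du = p - |b|^2 u - 2\langle b, u \rangle b + r,
  \end{equation}
  where, at every point at which $|u| \le 1$,
  \begin{equation}\label{eq.r}
    |r| \le (\theta + \eps)|b|^2 + \eps |b|\,|\nabla u| + L(1 + |b| + |\nabla u|).
  \end{equation}

  Proof. Let $z = \omega + e$ and $w = b + \eps z$, so that $w^\alpha = \Ad_{g^\alpha}^{-1} b^\alpha$. Conjugation by $\Ad_g$ turns $\partial_j$ into
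  $\partial_j + \ad \omega_j$. Hence equation~\eqref{eq.flow} for $b^\alpha$ becomes
  \begin{align*}
    Dw = {}& \sum_j \big(2[\omega_j, \partial_j w] + [\partial_j \omega_j, w] + [\omega_j, [\omega_j, w]]\big)\\
           & + \eps J(w,w) + \eps P_w \omega - |w|^2 w .
  \end{align*}
  Now $De = \eps^{-1}(Dw - Db) + \Delta\omega$. Substituting $w = b + \eps z$ we obtain~\eqref{eq.u} with
  $$
    r = \eps J(b,u) - E^{-1}(|b|^2 - P_b)\,\omega - 2E^{-1}\langle b, \omega \rangle b + E^{-1}\rho,
  $$
  where
  \begin{align*}
    \rho = {}& \Delta\omega + \eps J(b,\omega) + 2\sum_j [\omega_j, \partial_j z]
               + \frac1\eps \sum_j \big([\partial_j \omega_j, w] + [\omega_j, [\omega_j, w]]\big)\\
             & + \eps^2 J(z,z) + (P_w - P_b)\,\omega - \eps\big(|z^\alpha|^2 b + 2\langle b, z \rangle z\big) - \eps^2 |z^\alpha|^2 z .
  \end{align*}
  The eigenvalues of $|b|^2 - P_b$ on $\sss$ lie in $[0, |b|^2]$ and add up to $(n-1)|b|^2$. Its Hilbert--Schmidt norm on $\sss^d$ is therefore
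  at most $\sqrt{d(n-1)}\,|b|^2$, and by~\eqref{eq.HS} the second term of $r$ has norm at most $\theta |b|^2$.
  The operator $y \mapsto \langle b, y \rangle b$ has Hilbert--Schmidt norm $|b|^2$, so the third term has norm at most $2\delta|b|^2 \le \eps|b|^2$.

  If $|u| \le 1$, then $|z| \le 2E \le 2\sqrt{nd}$ and $|\nabla z| \le E(R + |\nabla u|)$. After expanding $w$, every term of $\rho$ contains a factor
  $\omega$ or $z$ or a derivative of one of them. Moreover, every term contains at most one factor of the form $b$ or $\nabla z$. Thus
  $|\rho| \le LE(1 + |b| + |\nabla u|)$, which proves the claim.

  \medskip

  The term $p$ in~\eqref{eq.u} is linear in $\nabla b$, and Lemma~\ref{lem.flow} bounds it only by $C\eps/\tau$, which is not integrable at $0$.
  We remove it by a change of the unknown. Put
  $$
    v = u - \tau p, \qquad S = |b|^2 + W .
  $$

  \medskip

  Claim 2. There are an absolute constant $C_1$ and a constant $L_1 = L_1(n,\eps,d,R)$ such that, at every point at which $|u| \le 1$ and $|v| \le 1$, we have
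  $|u - v| \le 6\eps$ and
  \begin{equation}\label{eq.v}
    D|v|^2 \le |b|^2(\theta^2 - |v|^2) + C_1 \eps S + L_1 .
  \end{equation}

  Proof. We use the bounds $\tau|\nabla b| \le 3$, $\tau|\nabla b|^2 \le S$, $\tau|\nabla^2 b| \le \sqrt S$ and $|b| \le \sqrt S$.
  The product rule gives
  $$
    DJ(u,b) = J(Du, b) + J(u, Db) - 2\sum_k J(\partial_k u, \partial_k b).
  $$
  Also, $\partial_k a(b)$ and $Da(b)$ differ from $a(\partial_k b)$ and $a(Db)$ only by terms in which derivatives fall on $\omega/E$.
  So~\eqref{eq.hyp} and~\eqref{eq.a} yield
  \begin{align*}
    |p|        &\le 2\eps|\nabla b|,\\
    |\nabla p| &\le \eps|\nabla b|\,|\nabla u| + 2\eps|\nabla^2 b| + L|\nabla b|,\\
    |Dp|       &\le \eps|\nabla b|\,|Du| + 2\eps|\nabla Db| + 2\eps|\nabla^2 b|\,|\nabla u| + L(|\nabla b| + |\nabla^2 b|).
  \end{align*}
  The first line gives $|u - v| \le 6\eps$. Since $\eps\tau|\nabla b| \le 1/2$, the second line gives
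  \begin{equation}\label{eq.grad}
    |\nabla u| \le 2|\nabla v| + 4\eps\sqrt S + L .
  \end{equation}
  For the third line we note that, by~\eqref{eq.flow} and~\eqref{eq.u},
  \begin{align*}
    \tau|\nabla Db|        &\le \tau\big(\eps|\nabla b|^2 + \eps|b|\,|\nabla^2 b| + 3|b|^2|\nabla b|\big) \le CS,\\
    \tau|\nabla b|\,|Du|   &\le \tau|\nabla b|\big(2\eps|\nabla b| + 3|b|^2 + |r|\big) \le CS + 3|r| .
  \end{align*}
  Together with~\eqref{eq.r} this shows that
  $$
    \tau|Dp| \le C\eps\big(S + \sqrt S\,|\nabla u|\big) + L\big(1 + \sqrt S + |\nabla u|\big).
  $$
  We have $Dv = Du - p - \tau Dp$, so $p$ cancels. Replacing $u$ by $v$ in the two cubic terms of~\eqref{eq.u} costs at most $18\eps|b|^2$. Hence
  $Dv = -|b|^2 v - 2\langle b, v \rangle b + r'$, where, by~\eqref{eq.r} and~\eqref{eq.grad},
  \begin{align*}
    |r'| &\le \theta|b|^2 + C\eps\big(S + \sqrt S\,|\nabla v|\big) + L\big(1 + \sqrt S + |\nabla v|\big)\\
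         &\le \theta|b|^2 + C\eps S + |\nabla v|^2 + L .
  \end{align*}
  The last step uses $C\eps\sqrt S\,|\nabla v| \le \frac12|\nabla v|^2 + \frac12 C^2\eps^2 S$, as well as
  $L|\nabla v| \le \frac12|\nabla v|^2 + \frac12 L^2$ and $L\sqrt S \le \eps S + L^2/\eps$. Finally, since $|v| \le 1$,
  $$
    D|v|^2 = 2\langle v, Dv \rangle - 2|\nabla v|^2 \le -2|b|^2|v|^2 + 2\theta|b|^2|v| + C\eps S + L .
  $$
  As $2\theta|v| \le \theta^2 + |v|^2$, the claim follows.

  \medskip

  Since $C_1$ is absolute, we can now choose $\eps$, depending only on $n$, so that the number $\sigma = \theta^2 + 11C_1\eps$ satisfies
  $$
    \sqrt{\sigma + \eps} + 6\eps \le \theta' .
  $$
  This fixes $d$. Given $R$, it also fixes $L_1$, and we put $\tau_0 = \eps/(L_1 + 1)$.

  Let $\tau_1 \le \tau_0$ be the largest time such that $|u| \le 1$ and $|v| \le 1$ on $[0,\tau_1] \times \TT^d$. On this set consider
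  $$
    Z = |v|^2 + C_1\eps\Psi - (L_1 + 1)\tau .
  $$
  By~\eqref{eq.v} and Lemma~\ref{lem.flow}, the terms containing $W$ cancel and
  $$
    DZ \le |b|^2\big(\theta^2 + 5C_1\eps - |v|^2\big) - 1 .
  $$
  At a point where $Z = \sigma$ we have $|v|^2 \ge \sigma - 6C_1\eps = \theta^2 + 5C_1\eps$, so $DZ < 0$. Since $Z = 0$ at time $0$,
  it follows that $Z < \sigma$ up to time $\tau_1$. Therefore $|v| \le \sqrt{\sigma + \eps}$ and $|u| \le |v| + 6\eps \le \theta'$ up to time $\tau_1$.
  Both bounds are less than $1$, so $\tau_1 = \tau_0$ by continuity.
\end{proof}

\begin{THM}\label{thm.smooth}
  For every nonabelian compact connected Lie group $K$ there is a $d_0$ such that $C^\infty(M,K)$ is not amenable
  for any compact smooth manifold $M$ of dimension at least $d_0$. The same holds in the $C^k$ topology for every $k \ge 3$.
\end{THM}
\begin{proof}
  Take $\eps$ and $d$ from Lemma~\ref{lem.compare}, and take $\tau_0$ corresponding to $R = 2\sqrt{nd}$. Let $d_0 = d + 1$.
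  The torus $\TT^d$ embeds into $\RR^{d+1}$, so we may regard it as a submanifold of $M$. We apply $\omega$ and $\Omega$ to elements of
  $G = C^\infty(M,K)$ after restricting them to $\TT^d$. For $x \in G$ let $\Theta(x)$ be the value at time $\tau_0$ of the solution
  of~\eqref{eq.flow} with initial field $\eps\Omega(x)$. By Lemma~\ref{lem.flow},
  $$
    |\Theta(x)| \le \tau_0^{-1/2} \quad \text{for all } x \in G .
  $$

  Let us show that $\Theta$ is uniformly continuous. Let $g \in G$ and $0 < \lambda \le 1$ satisfy
  $|\omega(g)| + |\nabla\omega(g)| + |\nabla^2\omega(g)| \le \lambda$ everywhere on $\TT^d$. The family consisting of $g$ alone satisfies~\eqref{eq.hyp}, so
  by Lemma~\ref{lem.compare},
  $$
    |\Theta(gx) - \Theta(x)| \le \eps\lambda\big(1 + \sqrt{nd}\,\big) + \tau_0^{-1/2}\, \|\Ad_g^{-1} - \mathrm{id}\|
  $$
  at every point of $\TT^d$. The right-hand side does not depend on $x$, and it tends to $0$ uniformly as $g \to 1$ in the $C^3$ topology.

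  Now let $\xi^\alpha$ run through the $2nd$ maps
  $$
    t \mapsto \cos(t_i)\,\eta_k, \qquad t \mapsto \sin(t_i)\,\eta_k \qquad (1 \le i \le d,\ 1 \le k \le n),
  $$
  each extended to a smooth map $M \to \sss$, and let $g^\alpha = \exp \xi^\alpha$. On $\TT^d$ all the values of $\xi^\alpha$ commute with each other, so
  $\omega^\alpha = \omega(g^\alpha) = \nabla\xi^\alpha$ and $\Ad_{g^\alpha}\,\omega^\alpha = \omega^\alpha$. From $\sin^2 + \cos^2 = 1$ we get
  $$
    \sum_\alpha \langle \omega^\alpha, y \rangle^2 = |y|^2, \qquad |\omega| = |\nabla\omega| = |\nabla^2\omega| = \sqrt{nd} .
  $$
  Thus~\eqref{eq.hyp} holds with $\lambda = 1$. Put
  $$
    \phi_\alpha(x) = \int_{\TT^d} \langle \Theta(x), \omega^\alpha \rangle .
  $$
  By the previous two paragraphs, $\phi_\alpha \in \RUC(G)$ for the $C^3$ topology, and hence for the finer ones.
  Using $\Ad_{g^\alpha}\,\omega^\alpha = \omega^\alpha$, Lemma~\ref{lem.compare} and the Cauchy--Schwarz inequality, we obtain for every $x \in G$
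  \begin{align*}
    \sum_\alpha \big(\phi_\alpha(g^\alpha x) - \phi_\alpha(x)\big)
      &= \int_{\TT^d} \sum_\alpha \big\langle \Ad_{g^\alpha}^{-1}\,\Theta(g^\alpha x) - \Theta(x),\, \omega^\alpha \big\rangle\\
      &= \eps \int_{\TT^d} \sum_\alpha \langle \omega^\alpha + e^\alpha, \omega^\alpha \rangle \ \ge\ \eps\, nd\,(1 - \theta') .
  \end{align*}
  This is~\eqref{eq.ponzi}, so $G$ has no invariant mean.
\end{proof}

We close by comparing the two answers. If $K$ is abelian, then $C^\infty(M,K)$ is abelian and hence amenable, so the hypothesis on $K$ in
Theorem~\ref{thm.smooth} cannot be dropped. For $K = U(m)$ or $SU(m)$ with $m \ge 2$, the groups considered in~\cite{CG}, the continuous
gauge group is always amenable, while the smooth one is not amenable in high dimension. By Theorem~\ref{thm.PA}, the latter
admits no pre-adjunction with any class of amenable groups. In the proof of Lemma~\ref{lem.compare} one can take $\eps$ of order $1/n$,
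which gives $d_0 = O(n^3)$, where $n$ is the least dimension of a simple ideal of $\kk$. We do not know the least dimension in which
amenability fails.

\end{document}
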